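# The Limits of Algorithmic Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sherstov (2018) proved that every $k$-DNF formula, on inputs of Hamming weight at most $n$, has approximate degree $O(n^{k/(k+1)})$. His principal example is the $k$-subset sum problem. The bound is known to be optimal for quantum query algorithms, but polynomials can outperform quantum algorithms, and its optimality for polynomials has been open for every $k\ge3$. We determine the approximate degree to be:

- $n^{3/4\pm o(1)}$ for the $3$-subset sum problem;
- $n^{4/5\pm o(1)}$ for the $4$-subset sum problem;
- $n^{1-k^{-\Theta(1)}}$ for the $k$-subset sum problem;
- $\Theta(n^{k/(k+1)})$ for the hardest $k$-DNF formulas, for every $k$.

The first two results answer, for $k=3$ and $k=4$, a question of Bun and Thaler (2017). The last shows that Sherstov's theorem is optimal for all $k$. These three results also give the optimal dependence on the error parameter. Our main tool is a descent argument that transfers bounds on a polynomial from heavily duplicated solutions to ordinary ones.

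## 1. Introduction

For a function $f\colon X\to\{0,1\}$ with $X\subseteq\{0,1\}^N$, the *$\epsilon$-approximate degree* $\deg_\epsilon(f)$ is the least degree of a real polynomial that is within $\epsilon$ of $f$ throughout $X$. This measure was introduced by Nisan and Szegedy [14]. It is at most twice the quantum query complexity [4], so a lower bound on approximate degree is stronger than the same lower bound on quantum queries.

We study functions whose positive instances have short certificates. Let $\{0,1\}^N_{\le n}$ denote the strings of Hamming weight at most $n$. Sherstov [17, Theorem 5.1] showed that if $f\colon\{0,1\}^N_{\le n}\to\{0,1\}$ is representable by a $k$-DNF or $k$-CNF formula, with $k$ fixed, then
$$\deg_\epsilon(f)=O\Bigl(n^{\frac k{k+1}}\bigl(\log\tfrac1\epsilon\bigr)^{\frac1{k+1}}\Bigr)\tag{1.1}$$
regardless of $N$. The exponent $k/(k+1)$ first appeared in the quantum algorithms of Ambainis [2] and Childs and Eisenberg [11]. Belovs and Špalek [7] proved it optimal for quantum algorithms, and Ambainis, Kokainis, and Vihrovs [3] recently gave an elementary proof.

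Those lower bounds do not apply to polynomials, and the two models can differ on natural problems. Surjectivity has quantum query complexity $\Theta(n)$ [5] but approximate degree $O(n^{3/4})$ [17]. For polynomials, the exponent in (1.1) was known to be optimal only for $k=1$ [14] and $k=2$ [1]. Bun, Kothari, and Thaler [9] and Mande, Thaler, and Zhu [13] obtained exponents approaching $3/4$ as $k\to\infty$, using the $k$-distinctness problem. Sherstov [18] constructed $k$-DNF formulas whose exponents approach $1$. None of these results matches (1.1) for any $k\geq3$.

### 1.1. $k$-Subset sum

Let $G$ be a finite Abelian group. Define $\mathrm{SUM}_{n,G,k}\colon G^n\to\{0,1\}$ to be $1$ if the entries in some $k$ distinct positions sum to $0$. The input is represented by a Boolean $n\times|G|$ matrix with a single $1$ in each row, so (1.1) applies. Bun and Thaler [10] asked whether this function has approximate degree $\Omega(n^{k/(k+1)})$. To our knowledge, the only previous lower bounds are those inherited from distinctness problems, all with exponent less than $3/4$. We prove:

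**Theorem 1.1** ($3$-subset sum and $4$-subset sum). *Fix $k\in\{3,4\}$ and $\delta>0$. Let $|G|\ge n^k$ be coprime to $k$. Then for $2^{-n}\le\epsilon\le1/3$,*
$$\deg_\epsilon(\mathrm{SUM}_{n,G,k})=\Omega\Bigl(n^{\frac k{k+1}-\delta}\bigl(\log\tfrac1\epsilon\bigr)^{\frac1{k+1}}\Bigr).$$

This matches (1.1) up to a factor of $n^{o(1)}$ for every setting of the error. For larger $k$, we show that the exponent approaches $1$ at a polynomial rate.

**Theorem 1.2** ($k$-subset sum). *Fix $k\ge3$. Let $|G|\ge n^k$ be coprime to $k$. Then*
$$\deg_{1/3}(\mathrm{SUM}_{n,G,k})=\Omega\bigl(n^{1-2k^{-0.66}}\bigr).$$

Both theorems remain valid when the entries are written in binary. For $|G|=O(n^k)$, the function is then a polynomial-size DNF formula in $O(n\log n)$ variables. Thus a standard problem attains the $n^{1-\delta}$ approximate degree previously known in $\mathsf{AC}^0$ for specially constructed functions [10, 18].

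### 1.2. $k$-DNF and $k$-CNF formulas

In the *$k$-orthogonal vectors problem* $\mathrm{OV}_{n,m,k}$, the input is a list of $n$ subsets of $\{1,\dots,m\}$, and the question is whether some $k$ of them have empty intersection. In the matrix representation, this is a $k$-DNF formula on inputs of Hamming weight $n$.

**Theorem 1.3** ($k$-DNF formulas). *Fix $k\ge2$, and let $m\ge2^{k-1}\binom nk$. Then for $2^{-n}\le\epsilon\le1/3$,*
$$\deg_\epsilon(\mathrm{OV}_{n,m,k})=\Theta\Bigl(n^{\frac k{k+1}}\bigl(\log\tfrac1\epsilon\bigr)^{\frac1{k+1}}\Bigr).$$

Therefore (1.1) is optimal up to a constant factor for every $k$ and $\epsilon$.

Our results have two limitations. We do not determine the exact exponent of $k$-subset sum for $k\ge5$. Also, the number of variables $N$ in Theorem 1.3 is exponential, so that theorem does not address the case $N=n$ or the existence of an $\mathsf{AC}^0$ function of linear approximate degree.

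### 1.3. Our techniques

*Subset sum.* Suppose that we plant $t$ independent solutions in a random list. The expected value of a bounded degree-$d$ polynomial is then a polynomial in $t$, bounded for $t\le n/k$. Markov's inequality gives $d=\Omega(\sqrt n)$. To do better, we show that this polynomial in $t$ behaves as though its degree were far smaller than $d$. We call this smaller quantity the *effective degree*.

For $k=3$, consider a solution whose three values each occur $r$ times. Interpolation expresses it as $\theta^{-3}$ times a bounded signed combination of solutions of multiplicity about $\theta r$, plus a remainder that involves many entries at once. The polynomial cannot respond to many such remainders simultaneously. It follows that dividing the multiplicity by $\theta$ also divides the effective degree by about $\theta$. Descending from $r=n/d$ to $r=1$ lowers the effective degree from $d$ to $d^2/n$, and the requirement $d^2/n\gtrsim\sqrt n$ gives the exponent $3/4$.

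For $k=4$, we duplicate both individual values and the ways of writing a partial sum as a pair of values. The descent trades one kind of duplication for the other. The argument also applies with sums of $k$ entries in place of entries, so it can be iterated to prove Theorem 1.2.

Several ingredients have precedents. Cancelling the low moments of multiplicities is the moment-matching method of Raskhodnikova et al. [15], which Kayal et al. [12] recently combined with Taylor truncation of bounded polynomials. Iterated amplification of approximate degree is due to Bun and Thaler [10], and our hard instances have the layered AND–OR form of those in [9, 10, 13]. Our contribution is the descent through many scales, which loses essentially nothing even when the AND gates have fan-in two or three.

*$k$-DNF formulas.* We give each $k$-set of positions its own secret-shared bit, in the spirit of Belovs and Rosmanis [6]. By polarization, a bounded polynomial then acts like a procedure that samples $d$ positions and outputs a number of magnitude $2^{O(d)}$. Such a sample is extremely unlikely to contain more than $O(d)$ planted solutions, which reduces the problem to the OR function.

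## 2. Preliminaries

### 2.1. Notation

We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. Throughout, $n$ is sufficiently large. Constants may depend on $k$, $\delta$, and other quantities declared constant, but never on $n$, $d$, $G$, or $\epsilon$. A *bounded combination* is a linear combination whose coefficients have absolute values summing to $O(1)$.

A real function on lists has *degree at most $d$* if it is a sum of functions that each depend on at most $d$ entries. Every polynomial of degree $d$ in the matrix or binary representation has this property.

### 2.2. Bounded polynomials

**Fact 2.1** ([8, 14]). *For $2^{-T}\le\epsilon\le2/5$, we have $\deg_\epsilon(\mathrm{OR}_T)=\Omega(\sqrt{T\log(1/\epsilon)})$.*

**Lemma 2.2.** *Let $Q(s_1,\dots,s_i)$ be a polynomial of degree at most $I$ with $|Q|\le1$ on $[0,1]^i$. Then its coefficient of $s_1\cdots s_i$ is at most $2^i(eI/i)^{2i}$ in absolute value.*

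*Proof.* V. A. Markov's inequality (see [16]) implies that a univariate polynomial of degree at most $I$, bounded by $1$ on $[-1,1]$, has $i$th derivative at most $I^{2i}/(1\cdot3\cdots(2i-1))$ there. After rescaling to $[0,1]$, its $i$th coefficient is at most $(2I)^{2i}/(2i)!\le(eI/i)^{2i}$.

Applied to $\tau\mapsto Q(\tau s)$, this bounds the degree-$i$ homogeneous part $Q_i$ on $[0,1]^i$. The desired coefficient is $\sum_{s\in\{0,1\}^i}(-1)^{i-|s|}Q_i(s)$. ∎

### 2.3. Series and interpolation

Call a multivariate polynomial an *$r$-series* if it has degree $O(r)$ and, for a constant $C$ and every $a$, the coefficients of its degree-$a$ monomials have absolute values summing to at most $C(Cr)^a/a!$. Its *order* is the least degree of a monomial in it.

A product of $O(r)$ factors of the form $1+x_t$ is an $r$-series. Bounded combinations of $r$-series are $r$-series, and an $r$-series is an $r'$-series for all $r'\ge r$.

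**Lemma 2.3** (Interpolation). *Let $K,q,b$ be constants and $r,\theta\ge1$ integers. Every $r$-series $f(x_1,\dots,x_q)$ of order at least $b$ can be written as*
$$f=\theta^{-b}\sum_{j\in\{0,\dots,K\}^q}c_j\prod_{t=1}^q(1+x_t)^{j_t\theta r}+E,$$
*where $c_j=O(1)$ and $E$ is a $\theta r$-series of order greater than $K$.*

*Proof.* Put $s=\theta r$. The quantity $\binom{js}as^{-a}$ is a polynomial in $j$ of degree $a$ with leading coefficient $1/a!$. The matrix of these quantities for $j,a\in\{0,\dots,K\}$ therefore has determinant $1$, by Vandermonde's formula. Its entries are $O(1)$, and hence so are those of its inverse.

Thus, for $a\le K$, the monomial $(sx)^a$ agrees modulo $x^{K+1}$ with a bounded combination of the polynomials $(1+x)^{js}$. Multiplying such identities handles every monomial in $sx_1,\dots,sx_q$ of degree at most $K$. Finally, a monomial of $f$ of degree $a\in[b,K]$ has coefficient $O(r^a)=O(\theta^{-b}s^a)$. ∎

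## 3. Effective degree

In this section and the next, we fix a finite Abelian group $G$ and integers $1\le d\le n$.

### 3.1. The algebra of planted entries

Introduce commuting indeterminates $z_g$ for $g\in G$. The monomial $z_{g_1}\cdots z_{g_j}$ represents planting the entries $g_1,\dots,g_j$ in an otherwise uniformly random list.

Formally, let $\mathcal P_m$ be the set of symmetric functions $p\colon G^m\to[-1,1]$ of degree at most $d$. For $j\le m$, define
$$\langle p,z_{g_1}\cdots z_{g_j}\rangle=\mathop{\mathbf E}_{u\in G^{m-j}}p(g_1,\dots,g_j,u),$$
and extend by linearity.

The *length* of a polynomial in the $z_g$ is its degree, and its *weight* is the sum of the absolute values of its coefficients. A *distribution* is a polynomial whose coefficients are nonnegative and sum to $1$. For $\xi$ of length at most $m$, let
$$\|\xi\|_m=\max_{p\in\mathcal P_m}|\langle p,\xi\rangle|.$$

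Planting a uniformly random entry has no effect. That is, $\langle p,\cdot\rangle$ vanishes on every multiple of $1-\mathbf E_gz_g$ of length at most $m$. We therefore compute modulo the relation $\mathbf E_gz_g=1$, and may bound length and weight using any representative.

**Fact 3.1.**

1. *If $\xi$ has length at most $m$, and $\zeta$ has length at most $m'$ and weight at most $w$, then $\|\zeta\xi\|_{m+m'}\le w\|\xi\|_m$.*
2. *If $d<i\le m$, then $\|(z_{g_1}-1)\cdots(z_{g_i}-1)\|_m=0$.*

*Proof.* For the first part, it suffices to consider a monomial $\zeta$. Fixing or averaging $m'$ arguments of a function in $\mathcal P_{m+m'}$ gives a function in $\mathcal P_m$, which proves the bound. For the second part, the product is a mixed difference in $i$ positions, and a function of at most $d$ entries ignores one of them. ∎

We will use the first part repeatedly to discard factors of a product at the cost of their weight.

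A distribution is *invariant* if it is unchanged by every substitution $z_g\mapsto z_{g+c}$, where $c\in G$. A *background* is an invariant distribution of length $O(n)$. For a family $\mathcal F$ of polynomials in the $z_g$, we write
$$\mathcal F\preceq\varphi(i)$$
on a given range of positive integers $i$ if there are a background $\beta$ and an integer constant $C$ such that
$$\|\beta\,\xi_1\cdots\xi_i\|_{Cn}\le(C\varphi(i))^i$$
for all $i$ in that range and all $\xi_1,\dots,\xi_i\in\mathcal F$. By Fact 3.1, this bound persists when $\beta$ is multiplied by another background. Any constant number of such bounds can therefore share one background.

### 3.2. Definition and Markov's inequality

A *planting family of capacity $R$*, where $1\le R\le n$, is a family of differences $L-U$. Here $L$ and $U$ are distributions of length $O(n/R)$, and $U$ ranges over a set of $O(1)$ invariant distributions. Such a family $\mathcal F$ has *effective degree $I$* if
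$$\mathcal F\preceq\frac{(I+i)^2}{Ri}\qquad(1\le i\le R).$$
This is an upper bound, and constant factors in $I$ are immaterial. Every planting family has effective degree $n$, because its members have weight at most $2$.

The next lemma shows that it suffices to check large values of $i$.

**Lemma 3.2.** *Let $\mathcal F$ be a planting family of capacity $R$. If $\mathcal F\preceq i/R$ for $I\le i\le R$, then $\mathcal F$ has effective degree $I$.*

*Proof.* Let $\beta$ and $C$ be given by the hypothesis, and put $c=1/(2eC)$. We use the background
$$\beta'=\beta\prod_UU^{\lceil R\rceil}.$$
For $i\ge I$, the required bound follows from the hypothesis. For $i\ge cR$, it follows from the weight bound $2^i$.

Now let $i<\min\{I,cR\}$, and fix $\xi_u=L_u-U_u\in\mathcal F$ for $u\in[i]$. Put $t=\lfloor cR/i\rfloor$. Since $ti\le R$, there is a product $\gamma$ of the distributions $U$ such that $\beta\gamma\prod_uU_u^{t-1}=\beta'$. For a large constant $C'$ and $p\in\mathcal P_{C'n}$, define
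$$\Phi(s)=\Bigl\langle p,\ \beta\gamma\prod_{u=1}^i(U_u+s_u\xi_u)^t\Bigr\rangle.$$
For $s\in[0,1]^i$, the second argument is a distribution, so $|\Phi(s)|\le1$.

By hypothesis, the homogeneous part of $\Phi$ of any degree $j>I$ is bounded on $[0,1]^i$ by
$$\binom{ti}j\Bigl(\frac{Cj}R\Bigr)^j\le(ecC)^j=2^{-j}.$$
Hence the part of $\Phi$ of degree at most $I$ is bounded by $2$. Its coefficient of $s_1\cdots s_i$ is $t^i\langle p,\beta'\xi_1\cdots\xi_i\rangle$. Lemma 2.2 and $t\ge cR/(2i)$ now give
$$|\langle p,\beta'\xi_1\cdots\xi_i\rangle|\le2\Bigl(\frac{2e^2I^2}{ti^2}\Bigr)^i\le\Bigl(\frac{8e^2I^2}{cRi}\Bigr)^i.\qquad∎$$

### 3.3. Series of high order

An *$r$-series in $\mathcal F$* is the result of substituting members of $\mathcal F$ for the variables of an $r$-series.

**Lemma 3.3.** *Let $\mathcal F$ have capacity $R$ and effective degree $I$. Let $\mathcal E$ be a family of $r$-series in $\mathcal F$ of order at least $K$, where $K\ge1$ is a constant. Put*
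$$\lambda(i)=\frac{r(I+i)^2}{Ri}.$$
*Then there is a constant $c>0$ such that $\mathcal E\preceq\lambda(i)^K$ on the range where $\lambda(i)\le c$.*

*Proof.* A product of $i$ members of $\mathcal E$ expands into products of $j$ members of $\mathcal F$, where $Ki\le j\le O(ri)$. For each $j$, the coefficients have absolute values summing to at most $C^i(Cri)^j/j!$. Since $ri/R\le\lambda(i)\le c$, we have $j\le R$ when $c$ is small.

The terms with a given $j$ therefore contribute at most
$$C^i\,\frac{(Cri)^j}{j!}\Bigl(\frac{C(I+j)^2}{Rj}\Bigr)^j\le C^i\bigl(eC^2\lambda(i)\bigr)^j,$$
where we used $(I+j)/j\le(I+i)/i$. Summing this geometric series over $j\ge Ki$ completes the proof. ∎

### 3.4. The descent lemma

From now on, fix a small constant $0<\alpha\le1/4$ and put
$$\theta=\lceil n^\alpha\rceil,\qquad\eta=\alpha^2.$$
Also fix a real number $1\le D\le n$. Call a family $\mathcal E$ *negligible from $J$* if $\mathcal E\preceq n^{-2/\eta}$ for $J\le i\le D$.

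**Lemma 3.4** (Descent). *Let $\mathcal F,\mathcal F'$ be planting families of capacities $R,R'$, where $D\le R\le R'$. Let $1/n\le\kappa\le R/(\theta R')$. Assume that:*

1. *$\mathcal F$ has effective degree $I$, and $\mathcal F'$ has effective degree $D$;*
2. *every member of $\mathcal F'$ equals $\kappa A+E$, where $A$ is a bounded combination of members of $\mathcal F$, and $E$ belongs to a family that is negligible from $J$.*

*Then $\mathcal F'$ has effective degree $J+n^\eta\sigma I$, where $\sigma=\sqrt{\kappa R'/R}$.*

*Proof.* By Lemma 3.2, it suffices to prove $\mathcal F'\preceq i/R'$ for $J/\eta+n^\eta\sigma I\le i\le R'$. For $i\ge D$, this follows from the first assumption. So let $i<D$, and abbreviate $\varphi(i)=(I+i)^2/(Ri)$. Note that $\kappa\varphi(i)\ge n^{-2}$.

Expand a product of $i$ expressions $\kappa A+E$ into $2^i$ terms. Each $A$ has weight $O(1)$ and length $O(n/R)$. So does each $E$, since it is the difference of a member of $\mathcal F'$ and $\kappa A$. Consider a term with $\ell$ factors of type $E$, multiplied by a common background.

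- If $\ell\ge\eta i$, then $J\le\ell\le D$. Discarding the other factors bounds the norm by $C^in^{-2i}\le(C\kappa\varphi(i))^i$.
- If $\ell<\eta i$, discard the factors of type $E$. Since $\varphi(i-\ell)\le2\varphi(i)$, the norm is at most $C^i(\kappa\varphi(i))^{i-\ell}\le(Cn^{2\eta}\kappa\varphi(i))^i$.

Thus $\mathcal F'\preceq n^{2\eta}\kappa\varphi(i)$. Using $i\ge n^\eta\sigma I$ and $n^{2\eta}\le\theta$, we obtain
$$n^{2\eta}\kappa\varphi(i)\le\frac{2n^{2\eta}\kappa I^2}{Ri}+\frac{2n^{2\eta}\kappa i}R\le\frac{4i}{R'}.\qquad∎$$

**Corollary 3.5.** *Suppose that Lemma 3.4 applies along a chain $\mathcal F_0,\dots,\mathcal F_t$ with $t\le1/\alpha$, with the same $\sigma$ at every step. Suppose that $\mathcal F_0$ has effective degree $B$, and that the step from $\mathcal F_{u-1}$ to $\mathcal F_u$ has $J=O(\sigma^uB)$. Then each $\mathcal F_u$ has effective degree $\theta\sigma^uB$.*

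*Proof.* By induction, $\mathcal F_u$ has effective degree $O(n^{\eta u}\sigma^uB)$. Moreover, $n^{\eta u}\le\theta$. ∎

## 4. The amplification theorem

For polynomial-valued functions $A,B$ on $G$, define
$$(A*B)(a)=\mathop{\mathbf E}_gA(g)B(a-g),\qquad A^\circ(a)=A(a)-\mathop{\mathbf E}_gA(g).$$
For a constant $k$, let
$$X_k(a)=\mathbf E[z_{g_1}\cdots z_{g_k}\mid g_1+\dots+g_k=a]-1.$$
Then $\mathcal X_k=\{X_k(a):a\in G\}$ is a planting family of capacity $n$. Our main technical result is as follows.

**Theorem 4.1** (Amplification). *Fix $k\ge1$, $b\in\{2,3,4\}$, and $\delta>0$. If $\mathcal X_k$ has effective degree $D$, where $1\le D\le n$, then $\mathcal X_{bk}$ has effective degree*
$$n^{1+\delta}\Bigl(\frac Dn\Bigr)^{(b+1)/2}.$$

We prove this with $\theta^{11}$ in place of $n^\delta$, which suffices because $\alpha$ is arbitrary.

### 4.1. Proof strategy

Abbreviate $X=X_k$ and $Z=1+X$. We will build chains of planting families from powers of $Z$, each ending in a family that contains $\mathcal X_{bk}$. Translating all entries by $c$ takes $Z(g)$ to $Z(g+kc)$. Averages such as $\mathbf E_gZ(g)^r$ are therefore invariant.

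We need two consequences of Lemma 3.3.

**Claim 4.2.** *A planting family of capacity $n/r$ whose members are $r$-series in $\mathcal X_k$ of order at least $1$ has effective degree $D$.*

*Proof.* Apply Lemma 3.3 with $K=1$ when $\lambda(i)\le c$, and the weight bound $2^i$ otherwise. ∎

Every family below consists of differences of averages of products of $O(r)$ factors $Z(g)$, where $n/r$ is its capacity. Claim 4.2 therefore applies to all of them. This supplies the assumption on $\mathcal F'$ in the first condition of Lemma 3.4.

**Claim 4.3.** *Any family of $\theta r$-series in $\mathcal X_k$ of order greater than $K$ satisfies $\preceq\theta^{-K}$ for $\theta^2rD^2/n\le i\le D$.*

*Proof.* On this range, $\lambda(i)\le4\theta rD^2/(ni)\le4/\theta$. ∎

Let $K\ge2/(\alpha\eta)$ be any integer constant. The family in Claim 4.3 is then negligible from $\theta^2rD^2/n$. Let $r_0$ be the largest power of $\theta$ not exceeding $n/D$. The multiplicity $r$ will range over $1,\theta,\dots,r_0$.

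### 4.2. Three summands

Let $\mathcal T_r$ consist of the elements
$$(Z^{r_1}*Z^{r_2}*Z^{r_3})^\circ(a),\qquad a\in G,\quad r_1,r_2,r_3\in\{0,r,\dots,Kr\}.$$
This is a planting family of capacity $n/r$. Define a linear map on polynomials $f(x_1,x_2,x_3)$ by
$$\Gamma_af=\mathop{\mathbf E}_{g_1+g_2+g_3=a}f(X(g_1),X(g_2),X(g_3))-\mathop{\mathbf E}_{g_1,g_2,g_3}f(X(g_1),X(g_2),X(g_3)).$$
In both expectations, any two of the $g_t$ are independent and uniform. Hence $\Gamma_a$ annihilates every monomial that omits a variable. The displayed member of $\mathcal T_r$ therefore equals $\Gamma_af$ for
$$f=\prod_{t=1}^3\bigl((1+x_t)^{r_t}-1\bigr),$$
an $r$-series of order at least $3$.

Apply Lemma 2.3 to $f$, and then apply $\Gamma_a$. This writes each member of $\mathcal T_r$ as $\theta^{-3}A+E$. Here $A$ is a bounded combination of members of $\mathcal T_{\theta r}$, and $E$ is covered by Claim 4.3. Thus Lemma 3.4 applies to the step from $\mathcal T_{\theta r}$ to $\mathcal T_r$, with
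$$\kappa=\theta^{-3},\qquad\sigma=\theta^{-1},\qquad J=\theta^2rD^2/n.$$

Start the chain at $r_0$ with $B=\theta^2r_0D^2/n\ge D$. By Corollary 3.5, $\mathcal T_1$ has effective degree $\theta^3D^2/n$. Since $\mathcal X_{3k}\subseteq\mathcal T_1$, this settles $b=3$.

### 4.3. Two summands

Let $\mathcal V_r$ consist of the elements
$$V_{(r_1,r_2)}(a)=(Z^{r_1}*Z^{r_2})(a)-1,\qquad a\in G,\quad r_1,r_2\in\{0,1,2,\dots,Kr\}.$$
This is a planting family of capacity $n/r$, with $U=1$. Note that $\mathcal V_r\subseteq\mathcal V_{\theta r}$. This time, define
$$\Gamma_af=\mathop{\mathbf E}_{g_1+g_2=a}f(X(g_1),X(g_2))-f(0,0).$$
Since $\mathbf E_gX(g)=0$, this map annihilates constant and linear terms. Every member of $\mathcal V_r$ is therefore the image of an $r$-series of order at least $2$. Lemma 2.3 gives
$$V_{(r_1,r_2)}(a)=\theta^{-2}\sum_{j\in\{0,\dots,K\}^2}c_jV_{\theta rj}(a)+T(a),\tag{4.1}$$
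where the coefficients $c_j=O(1)$ do not depend on $a$, and $T(a)$ is covered by Claim 4.3. The identity itself shows that $T(a)$ has weight $O(1)$.

Lemma 3.4 now applies with $\kappa=\theta^{-2}$, $\sigma=\theta^{-1/2}$, and
$$J=\theta^2rD^2/n\le\theta^2\sqrt{rD^3/n}.$$
Start at $r_0$ with $B=\theta^2\sqrt{r_0D^3/n}\ge D$. Corollary 3.5 shows that
$$\mathcal V_r\text{ has effective degree }\theta^3\sqrt{rD^3/n}.\tag{4.2}$$
Taking $r=1$ settles $b=2$.

### 4.4. Four summands

We may assume that $D\le n/\theta^2$, since otherwise the claimed effective degree exceeds $n$. Let $M$ be the largest power of $\theta$ with $M\le n/(\theta^2D)$. Choose integer constants $K_1$ and $K$, in that order, such that
$$K_1\ge\frac8{\alpha\eta},\qquad K\ge\frac4{\alpha^2}\Bigl(K_1+\frac2\eta\Bigr).\tag{4.3}$$
We use the results of Section 4.3 with this $K$.

For powers $r,N$ of $\theta$ with $rN\le M$, an *$(r,N)$-bundle* is a function of the form
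$$S(g)=\prod_{j\in\{0,\dots,K\}^2}\bigl(1+V_{rj}(g)\bigr)^{e_jN},\qquad e_j\in\{0,\dots,K_1\}.$$
A bundle plants $O(N)$ independent decompositions $g=g_1+g_2$, and represents each summand $O(r)$ times. Let
$$\mathcal Q_{r,N}=\{(S_1*S_2)^\circ(a):\ a\in G,\ S_1,S_2\text{ are }(r,N)\text{-bundles}\}.$$
There are $O(1)$ bundles, and translation by $c$ takes $S(g)$ to $S(g+2kc)$. Hence $\mathcal Q_{r,N}$ is a planting family of capacity $n/(rN)$. Moreover, $\mathcal X_{4k}\subseteq\mathcal Q_{1,1}$.

We descend in two phases:
$$(M,1)\to(M/\theta,\theta)\to\dots\to(1,M),\qquad(1,M)\to(1,M/\theta)\to\dots\to(1,1).$$

**Claim 4.4.** *At a step that ends at $(r,N)$, every new bundle $S'$ can be written as*
$$S'=1+\theta^{-1}A+H,$$
*where $A$ is a bounded combination of old bundles. The elements $H(g)$ form a family negligible from $J$, where $J=O(\theta^7rD^2/n)$ in the first phase and $J=\theta^8ND^3/n^2$ in the second.*

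We postpone the proof of the claim. Convolution with a constant gives a constant, so any two new bundles satisfy
$$(S_1'*S_2')^\circ=\theta^{-2}(A_1*A_2)^\circ+(H_1*S_2'+\theta^{-1}A_1*H_2)^\circ.$$
At each $a\in G$, the first term is $\theta^{-2}$ times a bounded combination of members of the old family. The second is a bounded combination of elements $H(g)$, each multiplied by a factor of weight $O(1)$ and length $O(M)$. By Fact 3.1, these second terms are negligible from $J$. Lemma 3.4 therefore applies with $\kappa=\theta^{-2}$.

In the first phase, the capacity stays at $n/M$, so $\sigma=\theta^{-1}$. Corollary 3.5 with $B=\theta^7MD^2/n\ge D$ shows that $\mathcal Q_{1,M}$ has effective degree $\theta^8D^2/n$.

In the second phase, $\sigma=\theta^{-1/2}$. Take $B=\theta^8D^2/n$. Then $J\le(N/M)B\le\sqrt{N/M}\,B$, as Corollary 3.5 requires. We conclude that $\mathcal Q_{1,1}$ has effective degree
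$$\frac{\theta^9D^2}{n\sqrt M}\le\theta^{11}\frac{D^{5/2}}{n^{3/2}}.$$
This settles $b=4$ and proves Theorem 4.1, subject to the claim.

*Proof of Claim 4.4.* First consider $N'$-series in $\mathcal V_s$ of order greater than $K_1$, where $s\le M$ is a power of $\theta$ and $N's\le\theta M$. For $i\le D$, equation (4.2) bounds the quantity in Lemma 3.3 by
$$\lambda(i)\le\frac{2\theta^6N's^2D^3}{n^2i}+\frac2\theta.$$
Any family $\mathcal E$ of such series therefore satisfies
$$\mathcal E\preceq\theta^{-K_1}\qquad(\theta^7N's^2D^3/n^2\le i\le D).\tag{4.4}$$

In the second phase, $S'-1$ is an $N$-series of order at least $1$ in the elements $V_j(g)$. Lemma 2.3, with $K_1$ in place of $K$, gives the required decomposition. The remainder $H$ is a $\theta N$-series in $\mathcal V_1$ of order greater than $K_1$. Now apply (4.4) with $N'=\theta N$ and $s=1$.

In the first phase, the old parameters are $(\theta r,N_0)$ with $N_0=N/\theta$. Fix $g$. Write $V'=(V_{rj}(g))_j$ and $V=(V_{\theta rj}(g))_j$, where $j\in\{0,\dots,K\}^2$. By (4.1),
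$$V'=\theta^{-2}W+T,$$
where each coordinate of $W$ is a bounded combination of the coordinates of $V$. We rewrite $S'(g)$ in three steps, with coefficients independent of $g$.

*Step 1: Truncation.* Expanding the product gives
$$S'(g)=1+f(NV')+E_1.$$
Here $f$ has degree at most $K_1$, bounded coefficients, and no constant term. The remainder $E_1$ is an $N$-series in $\mathcal V_r$ of order greater than $K_1$.

*Step 2: Change of multiplicity.* Telescoping each monomial of $f$ gives
$$f(NV')=f(\theta^{-1}N_0W)+H'',\qquad H''=\sum_j\zeta_jT_j,$$
where each $\zeta_j$ has weight $O(n^{K_1})$ and length $O(M)$.

*Step 3: Interpolation.* Since $f$ has no constant term, $f(\theta^{-1}N_0W)$ is $\theta^{-1}$ times an $N_0$-series in the coordinates of $V$. Apply Lemma 2.3 with $(N_0,1,0,K_1)$ in place of $(r,\theta,b,K)$. This writes the series as $A(g)+E_2$, where $A$ is a bounded combination of old bundles, and $E_2$ is an $N_0$-series in $\mathcal V_{\theta r}$ of order greater than $K_1$.

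We have obtained the required decomposition with $H(g)=H'+H''$, where $H'=E_1+\theta^{-1}E_2$. The element $H(g)=S'(g)-1-\theta^{-1}A(g)$ has weight $O(1)$. It follows that both $H'$ and $H''$ have weight $O(n^{K_1})$ and length $O(M)$.

The element $H'$ is an $N$-series in $\mathcal V_{\theta r}$ of order greater than $K_1$. Since $Nr=M$, the bound (4.4) applies to these elements for $\theta^7rD^2/n\le i\le D$.

Finally, let $(4/\alpha)\theta^7rD^2/n\le i\le D$, and expand a product of $i$ elements $H'+H''$. Consider a term with $\ell$ factors $H''$, multiplied by a common background.

- If $\ell<\alpha i/4$, discard these factors and apply (4.4) to the others, which number at least $i/2$. The norm is at most
$$C^in^{\alpha K_1i/4}\theta^{-K_1i/2}\le C^in^{-\alpha K_1i/4}.$$
- If $\ell\ge\alpha i/4$, expand each $H''$, discard everything except the $\ell$ factors $T_j$, and apply Claim 4.3. The norm is at most
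$$C^in^{K_1i}\theta^{-K\ell}\le C^in^{(K_1-\alpha^2K/4)i}.$$

By (4.3), both bounds are at most $(Cn^{-2/\eta})^i$. Summing over the $2^i$ terms proves the claim. ∎

## 5. $k$-Subset sum

Define
$$\mu(k)=\max\{(3/2)^a\,2^b\,(5/2)^c:\ a,b,c\in\{0,1,2,\dots\},\ 2^a3^b4^c\le k\}.$$

**Lemma 5.1.** *For fixed $k\ge1$ and $\delta>0$, and all $1\le d\le n$, the family $\mathcal X_k$ has effective degree $n^\delta\bigl(1+n(d/n)^{\mu(k)}\bigr)$.*

*Proof.* By the second part of Fact 3.1 and Lemma 3.2, $\mathcal X_1$ has effective degree $d$. Apply Theorem 4.1 a constant number of times, with a sufficiently small constant in place of $\delta$. Before each application, round the current bound into $[1,n]$ if necessary. This gives the stated bound for $\mathcal X_{k'}$, where $k'=2^a3^b4^c\le k$ attains the maximum in $\mu(k)$.

Finally, $X_{j+1}(a)=\mathbf E_g\,z_gX_j(a-g)$. By Fact 3.1, any effective degree of $\mathcal X_j$ is also an effective degree of $\mathcal X_{j+1}$. ∎

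**Theorem 5.2.** *Fix $k\ge3$ and $\delta>0$. Let $|G|\ge n^k$ be coprime to $k$. Then for $2^{-n}\le\epsilon\le1/3$,*
$$\deg_\epsilon(\mathrm{SUM}_{n,G,k})=\Omega\Bigl(n^{1-\delta}\Bigl(\frac{\log(1/\epsilon)}n\Bigr)^{\frac1{2\mu(k)}}\Bigr).$$

*Proof.* We may assume that $\delta<1/2$. Let $p\colon G^n\to\mathbb R$ be an $\epsilon$-error approximant of degree $d\geq1$. After averaging over permutations of the list, we have $\frac34p\in\mathcal P_n$.

Let $C$ be the constant in the bound supplied by Lemma 5.1, and apply that lemma with $n'=\lfloor n/C\rfloor$ in place of $n$. We may assume that $d\le n'$, since otherwise there is nothing to prove. We obtain a background $\beta$ such that for $1\le i\le n'$,
$$\tfrac34\,|\langle p,\beta X_k(0)^i\rangle|\le\Bigl(\frac{C(D+i)^2}{n'i}\Bigr)^i,\qquad D=O\bigl(n^\delta+n^{1+\delta}(d/n)^{\mu(k)}\bigr).\tag{5.1}$$

Define $F(j)=\langle p,\beta(1+X_k(0))^j\rangle$. For $j\ge1$, every list in the corresponding distribution has a solution, so $|F(j)-1|\le\epsilon$.

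For $j=0$, the distribution is invariant under adding a uniformly random $c\in G$ to every entry. This adds $kc$ to each $k$-wise sum, and $kc$ is uniform because $k$ is coprime to $|G|$. A solution therefore exists with probability at most $\binom nk/|G|\le1/6$, and $F(0)\le1/6+\epsilon$. It follows that
$$|\langle p,\beta X_k(0)^i\rangle|=\Bigl|\sum_{j=0}^i(-1)^{i-j}\binom ij(F(j)-1)\Bigr|\ge\frac56-2^i\epsilon.$$

Take
$$i=\min\Bigl\{\Bigl\lfloor\log\frac2{3\epsilon}\Bigr\rfloor,\ \Bigl\lfloor\frac{n'}{32C}\Bigr\rfloor\Bigr\}=\Omega\Bigl(\log\frac1\epsilon\Bigr).$$
The left-hand side of (5.1) is then at least $1/8$, so $(D+i)^2\ge n'i/(8C)$. The upper bound on $i$ gives $D=\Omega(\sqrt{ni})$. Substituting for $D$ yields $(d/n)^{\mu(k)}=\Omega(n^{-\delta}\sqrt{i/n})$, which implies the theorem. ∎

Since $\mu(3)=2$ and $\mu(4)=5/2$, this proves Theorem 1.1. In general,
$$\mu(k)\ge(5/2)^{\lfloor\log_4k\rfloor}\ge\tfrac25k^{0.66},$$
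which proves Theorem 1.2.

## 6. $k$-DNF and $k$-CNF formulas

This section is independent of Sections 3–5. All hypergraphs in it are $k$-uniform. For a hypergraph $H$ and a map $\phi$ into its vertex set, let $\phi^*H$ consist of the $k$-sets $e$ with $\phi(e)\in H$. A function of hypergraphs on $[n]$ has *vertex degree at most $d$* if it is a sum of functions that each depend only on the subhypergraph induced by $d$ fixed vertices.

### 6.1. A sampling lemma

The following is a form of the classical polarization inequality.

**Lemma 6.1.** *Let $q$ be an isomorphism-invariant function of hypergraphs on $[n]$, of vertex degree at most $d\le n$. Then there is a function $B$ of hypergraphs on $[d]$ such that*
$$q(H)=\mathop{\mathbf E}_\phi B(\phi^*H),\qquad\|B\|_\infty\le(2e)^d\|q\|_\infty,$$
*where $\phi\colon[d]\to[n]$ is a uniformly random injection.*

*Proof.* Averaging the decomposition of $q$ over vertex permutations gives an isomorphism-invariant $B$ that satisfies the identity. It remains to bound $B$.

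Fix a hypergraph $F$ on $[d]$ and a nonempty set $S\subseteq[d]$. If $\psi\colon[n]\to S$ is a uniformly random map, then $\psi\circ\phi$ is a uniformly random map from $[d]$ to $S$. Hence
$$\Bigl|\sum_{\chi\colon[d]\to S}B(\chi^*F)\Bigr|=|S|^d\,\bigl|\mathop{\mathbf E}_\psi q(\psi^*F)\bigr|\le d^d\|q\|_\infty.$$
Inclusion-exclusion over $S$ isolates the bijections $\chi$, whose total contribution is $d!\,B(F)$. Therefore
$$|B(F)|\le\frac{2^dd^d}{d!}\|q\|_\infty\le(2e)^d\|q\|_\infty.\qquad∎$$

### 6.2. Proof of Theorem 1.3

The upper bound is (1.1). For the lower bound, let $p$ be an $\epsilon$-error approximant for $\mathrm{OV}_{n,m,k}$ of degree $d\le n$.

*Step 1: Encoding hypergraphs.* Use as the universe the pairs $(e,y)$, where $e$ is a $k$-subset of $[n]$ and $y\in\{0,1\}^e$ has even parity. There are $2^{k-1}\binom nk\le m$ such pairs.

Given a hypergraph $H$, choose independent strings $\rho_e\in\{0,1\}^e$, each uniform subject to having odd parity exactly when $e\in H$. Define
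$$A_v=\{(e,y):v\in e,\ y_v=\rho_{e,v}\},\qquad v\in[n].$$
The intersection $\bigcap_{v\in e}A_v$ is $\{(e,\rho_e)\}$ if $e\notin H$, and is empty otherwise. Thus $q(H)=\mathbf E\,p(A_1,\dots,A_n)$ is within $\epsilon$ of the indicator that $H$ is nonempty.

Any proper subset of the bits of $\rho_e$ is uniformly distributed. The distribution of $(A_v)_{v\in S}$ therefore depends only on the edges of $H$ inside $S$, so $q$ has vertex degree at most $d$. In particular, $d\ge k$. Average $q$ over vertex permutations, and let $B$ be given by Lemma 6.1.

*Step 2: Reduction to OR.* Put
$$\pi=\binom dk\Big/\binom nk\le\Bigl(\frac dn\Bigr)^k,\qquad T=\lceil d/\pi\rceil.$$
Choose independent uniformly random $k$-sets $e_1,\dots,e_T$. For $x\in\{0,1\}^T$, let $H_x=\{e_j:x_j=1\}$. The distribution of $H_x$ is invariant under vertex permutations, so
$$P(x):=\mathbf E\,q(H_x)=\mathbf E\,B(H_x|_{[d]}).$$
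This function is within $\epsilon$ of $\mathrm{OR}_T$.

Let $\mathcal G$ be the event that fewer than $20d$ of the sets $e_j$ lie inside $[d]$. This event does not depend on $x$. Define
$$\tilde P(x)=\mathbf E\bigl[B(H_x|_{[d]})\,\mathbf 1_{\mathcal G}\bigr].$$
Then $\tilde P$ is an average of functions of at most $20d$ bits, so it has degree at most $20d$. Since $T\pi\le2d$,
$$\|P-\tilde P\|_\infty\le\frac43(2e)^d\binom T{20d}\pi^{20d}\le\frac43(2e)^d\Bigl(\frac e{10}\Bigr)^{20d}\le\frac{2^{-d}}{10}.$$

Let $\Delta=\min\{d,\log(1/\epsilon)\}\le T$. We have shown that $\tilde P$ approximates $\mathrm{OR}_T$ within $1.1\cdot2^{-\Delta}\le2/5$. Fact 2.1 gives
$$d^2=\Omega(T\Delta)=\Omega\bigl(d\,(n/d)^k\Delta\bigr),$$
that is, $d^{k+1}=\Omega(n^k\Delta)$. If $\Delta=\log(1/\epsilon)$, this is the claimed bound. If $\Delta=d$, it gives $d=\Omega(n)$, which suffices because $\log(1/\epsilon)\le n$. ∎

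Negation gives the same lower bound for $k$-CNF formulas.
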